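# Poincaré duality in every positive characteristic but not in characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a group with a finite classifying space which satisfies Poincaré duality over every field of positive characteristic, but not over $\mathbf Q$ or $\mathbf Z$. It is the fundamental group of a closed manifold which is not aspherical, but whose higher homotopy groups are all $\mathbf Q$-vector spaces.

More generally, we determine exactly the sets of characteristics over which a group with a finite classifying space can satisfy Poincaré duality. They are the cofinite sets containing $0$ and the recursively enumerable sets of primes. The main step is the construction of a non-zero $\mathbf Q$-vector space with a finite free resolution over the integral group ring of such a group.

## 1. Introduction

The purpose of this paper is to determine how Poincaré duality for groups depends on the field of coefficients. Let $\Gamma$ be a group of type $F$, that is, the fundamental group of a finite aspherical complex. One says that $\Gamma$ is a *Poincaré duality group of dimension $n$* over a commutative ring $\Lambda$ if $H^i(\Gamma,\Lambda\Gamma)$ vanishes for $i\ne n$ and is free of rank one over $\Lambda$ for $i=n$. Over a field, this condition depends only on the characteristic. We write $\Sigma(\Gamma)\subset\{0,2,3,5,\dots\}$ for the set of characteristics in which it holds for some $n$.

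Duality over $\mathbf Z$ implies duality over every field. Bestvina and Mess [BM] showed, using Coxeter groups, that the cohomological dimension of a torsion-free group can depend on the coefficients. Dicks–Leary [DL] and Davis [D2] obtained in this way groups which satisfy Poincaré duality over $\mathbf Q$ but not over $\mathbf Z$. These examples are governed by the homology of a finite simplicial complex, so for them duality over one field $\mathbf F_p$ already forces duality over $\mathbf Q$.

This leaves the opposite question, which to our knowledge has remained open: does duality modulo $p$ for *every* prime $p$ imply duality over $\mathbf Z$? The answer is no.

**Theorem 1.1.** *There is a group of type $F$ which is a Poincaré duality group over every field of positive characteristic, but not over $\mathbf Q$, and hence not over $\mathbf Z$.*

The same example has a consequence in homotopy theory. By theorems of Serre [S2] and McGibbon–Neisendorfer [MN], a simply connected finite-dimensional complex with non-zero reduced mod $p$ homology has $p$-torsion in infinitely many homotopy groups. In particular, a simply connected finite complex with torsion-free homotopy groups is contractible. One might expect that any finite complex with torsion-free higher homotopy groups is aspherical. This is false, even for manifolds.

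**Theorem 1.2.** *There is a closed manifold $M$ which is not aspherical, and such that $\pi_i(M)$ is a $\mathbf Q$-vector space for every $i\ge2$.*

Theorem 1.1 is a special case of the following classification.

**Theorem 1.3.** *Let $\Sigma$ be a set of characteristics. There is a group $\Gamma$ of type $F$ with $\Sigma(\Gamma)=\Sigma$ if and only if one of the following holds:*

1. *$0\in\Sigma$, and $\Sigma$ contains all but finitely many primes;*
2. *$0\notin\Sigma$, and $\Sigma$ is a recursively enumerable set of primes.*

*In either case, for every $n\ge83$, one may take $\Gamma$ to be the fundamental group of a closed orientable $n$-manifold, with duality holding in dimension $n$.*

The necessity of these conditions is formal, and the examples of type (1) are those of [DL, D2]. Finite sets of type (2) are also easy to realize (see Remark 5.3). The real content of the theorem is the realization of infinite sets of type (2). It rests on the following algebraic result.

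**Theorem 1.4.** *There is a group $G$, with a finite classifying space of dimension $25$, with the following property. Let $S$ be a recursively enumerable set of primes, and let $N$ be a positive even integer. Then there is a non-zero $\mathbf ZG$-module $V$ such that:*

1. *$V$ has a resolution of length $19$ by finitely generated free $\mathbf ZG$-modules;*
2. *$V$ is torsion-free as an abelian group;*
3. *$V=pV$ if and only if $p\in S$ or $p\mid N$.*

*In particular, if $S$ contains every prime, then $V$ is a $\mathbf Q$-vector space.*

This should be compared with the work of P. Hall [Ha]. He showed that a finitely generated module over a polycyclic group cannot be a non-zero $\mathbf Q$-vector space, and he found such modules over other finitely generated groups. For our purposes finite generation, or even finite presentation, is not enough. We need the whole resolution to be finite, and we need the group to be of type $F$.

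Three ideas enter the proof.

The first is to construct a group of type $F$ and a module $P$ over it which has a finite free resolution and satisfies $P\simeq P\oplus P$. The algebras of Leavitt and Cohn [Le, Co] then act on $P$. Consequently, any machine with finitely many stacks defines an endomorphism $u$ of a tensor power of $P$. Grabowski [Gr] encoded Turing machines in group rings using idempotents from finite subgroups. Here $P$ replaces those idempotents, which we cannot use because our groups must be torsion-free.

The second is to find a machine for which $u$ is nilpotent modulo $p$ exactly when $p\in S$. Nilpotence is a statement about all configurations, including those which never arise from a valid input. We handle these by Hooper's idea [Ho] of making a machine restart itself recursively; our recursion resembles the one in [COT]. The module $V$ is the direct limit of the iterates of $u$.

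The third is to realize $V$ as the homology of the universal cover of a finite complex, and to apply Davis' reflection group trick [D1, D3].

The paper is arranged in the same order. Section 2 constructs $P$. Section 3 constructs $u$ and proves Theorem 1.4. Section 4 constructs the finite complexes, and Section 5 proves Theorems 1.1–1.3.

## Notation

The letter $p$ denotes a prime, and $k$ denotes a field. Unadorned tensor products are over $\mathbf Z$. A *finite free resolution* is a resolution of finite length by finitely generated free modules. We write $\widetilde X$ for the universal cover of a connected complex $X$, and $\overline H_*$ for reduced homology.

## 2. Some noncommutative algebra

### 2.1. The algebra of stacks

Let $\mathscr A$ be a finite non-empty alphabet. Let $C$ be the ring generated by elements $s_a,s_a^*$, for $a\in\mathscr A$, subject to the relations
$$s_a^*s_b=\delta_{ab}.$$
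For a word $v=a_1\cdots a_r$, put $s_v=s_{a_1}\cdots s_{a_r}$ and $s_v^*=s_{a_r}^*\cdots s_{a_1}^*$.

Let $R=C^{\otimes6}$. A *configuration* is a $6$-tuple of finite words. We regard these words as the contents of six stacks, with the first letter on top. Taking tensor products defines elements $s_v,s_v^*\in R$ for every configuration $v$. We have $s_v^*s_v=1$, and the elements $s_ws_v^*$ span $R$.

The ring $R$ acts on the free abelian group on the set of configurations. The element $s_v$ sends $c$ to the concatenation $vc$. The element $s_v^*$ sends $vc$ to $c$, and kills the configurations which do not begin with $v$.

**Lemma 2.1.** *For every commutative ring $\Lambda$, the action of $R\otimes\Lambda$ on the free $\Lambda$-module on the configurations is faithful.*

*Proof.* Consider a finite sum $\sum\lambda_{w,v}s_ws_v^*$ whose coefficients are not all zero. Among the $v$ which occur with a non-zero coefficient, choose one, $v_0$, of least total length. No other such $v$ is a prefix of $v_0$. The sum therefore sends $v_0$ to $\sum_w\lambda_{w,v_0}w\ne0$. ∎

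### 2.2. A module isomorphic to its double

Let $A=\mathbf Z^3$, written multiplicatively with basis $x,y,z$. Let $\alpha$ and $\beta$ be the endomorphisms of $A$ which fix $x$ and $z$ and satisfy
$$\alpha(y)=y^2,\qquad \beta(y)=xy.$$
Both are injective. Form the double HNN extension
$$H=\langle A,a,b\mid aga^{-1}=\alpha(g),\ bgb^{-1}=\beta(g)\ \text{ for } g\in A\rangle.$$
This is the fundamental group of a finite graph of groups whose vertex and edge groups are all $\mathbf Z^3$. It therefore contains $A$ and has a finite classifying space of dimension $4$.

Fix a positive even integer $N$. Let $U_\pm$ be the group $\mathbf Z[1/N]$, with $x$, $y$ and $z$ acting by $-1$, $\pm1$ and $N$ respectively. Put
$$P=\mathrm{Ind}_A^H\,U_+=\mathbf ZH\otimes_{\mathbf ZA}U_+.$$
This is a non-zero free $\mathbf Z[1/N]$-module.

**Lemma 2.2.** *The $\mathbf ZH$-module $P$ has a finite free resolution of length $3$, and $P\simeq P\oplus P$.*

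*Proof.* The module $U_+$ is the quotient of $\mathbf ZA$ by the regular sequence $x+1,\ y-1,\ z-N$. Inducing the Koszul complex to $H$ gives the resolution.

Let $A'=\alpha(A)=\langle x,y^2,z\rangle$. Conjugation by $a$ carries the $A$-module $U_+$ to the $A'$-module $U_+|_{A'}$. Since $2$ is invertible in $\mathbf Z[1/N]$, we have
$$\mathrm{Ind}_{A'}^A(U_+|_{A'})\simeq U_+\oplus U_-.$$
It follows that
$$P\simeq\mathrm{Ind}_{A'}^H(U_+|_{A'})\simeq P\oplus\mathrm{Ind}_A^H\,U_-.$$
Finally, $U_-$ is the twist of $U_+$ by the automorphism $\beta$. Conjugation by $b$ therefore shows that $\mathrm{Ind}_A^H\,U_-\simeq P$. ∎

**Corollary 2.3.** *For every alphabet $\mathscr A$, the ring $R$ acts unitally on $P^{\otimes6}$ by $\mathbf Z[H^6]$-linear endomorphisms.*

*Proof.* Choose an isomorphism $P\simeq\bigoplus_{a\in\mathscr A}P$. Let $s_a$ and $s_a^*$ act on $P$ as the inclusion of the $a$-th summand and the projection onto it. Now take tensor products. ∎

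## 3. Operators which are nilpotent modulo $p$

The main result of this section is the following.

**Proposition 3.1.** *Let $S$ be a recursively enumerable set of primes. There are an alphabet $\mathscr A$ and an element $u\in R$ such that:*

1. *For every $p\in S$, the image of $u$ in $R\otimes\mathbf F_p$ is nilpotent.*
2. *For arbitrarily large $t$, there are configurations $v,v'$ and a positive integer $\mu$, all of whose prime factors lie in $S$, such that $s_{v'}^*\,u^t\,s_v=\mu$.*

### 3.1. The machine

A *rule* is a pair of configurations $v\to w$. It applies to any configuration of the form $vc$, and replaces it by $wc$. A *machine* is a finite set of rules, and its *operator* is $u=\sum s_ws_v^*$, summed over the rules. Thus the coefficient of $c'$ in $u^tc$ is the number of sequences of $t$ rules leading from $c$ to $c'$.

We first fix a deterministic two-counter machine $\Pi$ with the following properties.

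- It starts with both counters at zero and runs forever.
- Each step depends only on the state and on which counters are zero. It changes each counter by at most one, and may emit one of two signals, $\tau$ or $\kappa$.
- The sequence of emitted signals is the concatenation of the words $\tau^{p-1}\kappa$, as $p$ runs through an enumeration of $S$. This sequence is allowed to be finite or empty.

A Turing machine can emit such a sequence, because $S$ is recursively enumerable. A two-counter machine can simulate any Turing machine [Mi, Chapter 14], so $\Pi$ exists.

We next describe a deterministic machine with six stacks, which we call the *skeleton*. Four of the stacks hold counters. The *value* of such a stack is the number of consecutive letters $1$ at its top. We *open* a counter by pushing a letter $\#$, and *close* it by popping $\#$. We increment by pushing $1$, and decrement by popping $1$. We test for zero by reading whether the top letter is $1$ or $\#$. Whenever a letter required by an instruction is absent, no rule applies and the machine halts.

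The six stacks are used as follows.

- Two are *space stacks*. At each moment one is called $\mathsf X$ and the other $\mathsf Y$. We denote their values by $\mathsf x$ and $\mathsf y$.
- Two are *work stacks*, which hold the counters of $\Pi$.
- One is the *frame stack*. Each of its letters, called a *frame*, records a state of $\Pi$ and a return address.
- The top letter of the last stack records the current instruction, and which space stack is called $\mathsf X$.

The skeleton executes the following recursive procedure.

> **Line 0.** Open a counter on $\mathsf Y$ and on each work stack. Push a frame containing the initial state of $\Pi$.
>
> **Line 1.** While $\mathsf x>0$: decrement $\mathsf X$; *call*; increment $\mathsf Y$; perform one step of $\Pi$.
>
> **Line 2.** While $\mathsf y>0$: decrement $\mathsf Y$; *call*; increment $\mathsf X$; decrement each work stack of positive value.
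>
> **Line 3.** Close the counters on $\mathsf Y$ and on the work stacks. Pop the top frame, and *return*.

A step of $\Pi$ uses the state in the top frame and the top counters of the work stacks. To *call* means to record in the top frame whether we are in line 1 or line 2, to exchange the names $\mathsf X$ and $\mathsf Y$, and to go to line 0. To *return* means to exchange the names again, and to resume immediately after the call recorded in the frame which is now on top. The *argument* of a call is the value of $\mathsf x$ on arrival at line 0.

Each instruction reads and changes boundedly many letters at the tops of the stacks. So the skeleton is given by finitely many rules, at most one of which applies to any configuration.

**Lemma 3.2.** *Suppose that a call is made with $\mathsf X$ beginning with $1^j\#$. Then the call returns after a number of steps which depends only on $j$ and is at least $j$. It leaves the space, work and frame stacks as it found them. Of their original contents, it reads only the prefix $1^j\#$ of $\mathsf X$.*

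*Proof.* We use induction on $j$. Line 1 makes calls with arguments $0,1,\dots,j-1$, each of which restores the stacks. At the end of line 1 we have $\mathsf x=0$ and $\mathsf y=j$. The machine $\Pi$ has performed $j$ steps, so its counters are at most $j$.

Line 2 makes calls with arguments $j-1,\dots,0$. At its end, $\mathsf x=j$, $\mathsf y=0$, and both work counters are zero. Line 3 then undoes line 0. ∎

Let $D(m)$ be an upper bound for the duration of these calls for $j\le m$. We record two consequences.

- Any call with argument less than $m$ returns or halts within $D(m)$ steps. If it returns, it has restored the stacks.
- Any call with argument at least $m$ begins exactly as a call on $1^m\#$ does. Within $D(m)$ steps, the frame which it creates has performed the first $m$ steps of $\Pi$.

### 3.2. Runs from arbitrary configurations

**Lemma 3.3.** *For every $m\ge1$ there is an integer $T(m)$ with the following property. In any run of the skeleton of length $T(m)$, starting from any configuration, some frame is created and then performs the first $m$ steps of $\Pi$.*

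*Proof.* If the run starts at line 0, we regard this as a call. By the second consequence above, it suffices to bound the length of a run in which every call has argument less than $m$.

In such a run, each call lasts at most $D(m)$ steps. Outside these calls, the top frame is one of those present at the start, which we call *old*. An old frame makes at most $m$ calls in line 1, since their arguments strictly increase. It makes at most $m$ calls in line 2, since their arguments strictly decrease. Thus each old frame, once on top, returns or halts within a time bounded in terms of $m$. It remains to bound the number of old frames which are resumed by the return of another old frame.

Suppose that an old frame is resumed in this way with $\mathsf y=e$. We claim that, if it later returns, it does so with $\mathsf x\ge e+1$. If it is resumed in line 1, it reaches line 2 with $\mathsf y\ge e+1$, and line 2 transfers all of $\mathsf y$ to $\mathsf x$. If it is resumed in line 2, it increments $\mathsf x$ once, and then transfers $e$ further units. This proves the claim. Since returning exchanges the two names, the next old frame is resumed with $\mathsf y\ge e+1$.

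The successive values of $e$ therefore strictly increase. A frame resumed with $e\ge m+1$ cannot return without making a call, and its next call has argument at least $e-1\ge m$. Hence at most $m+2$ old frames are resumed in this way. ∎

### 3.3. Proof of Proposition 3.1

We obtain our machine from the skeleton by adding a *flag*, equal to $0$ or $1$, to every frame. The flag behaves as follows.

- A frame is created with flag $0$.
- When its copy of $\Pi$ emits $\tau$, flag $0$ may either remain $0$ or become $1$, and flag $1$ remains $1$. This is the only situation in which two rules apply.
- When its copy of $\Pi$ emits $\kappa$, the flag becomes $0$.
- A frame may be popped in line 3 only if its flag is $0$.

Nothing else changes a flag or depends on one. Let $u$ be the operator of this machine.

A run from a given configuration consists of the unique run of the skeleton, together with a history for the flag of each frame. The histories of different frames are chosen independently. So each coefficient of $u^tc$ is a product, over the frames, of numbers of flag histories.

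Let $e_0,e_1$ be basis vectors corresponding to the two flags. The two signals act by
$$\tau:\ e_0\mapsto e_0+e_1,\quad e_1\mapsto e_1,\qquad\qquad\kappa:\ e_0\mapsto e_0,\quad e_1\mapsto e_0.$$
Hence the word $\tau^{p-1}\kappa$, read from left to right, sends $e_0$ to $pe_0$. For a frame created during the run, the histories are therefore counted at each moment by a vector
$$\nu\,(e_0+ie_1).\tag{3.1}$$
Here $\nu$ is the product of the primes whose words this frame has completed, and $i$ is the number of signals it has emitted since then.

*Proof of (1).* Let $p\in S$. Choose $m$ such that $\Pi$ completes the word for $p$ within $m$ steps. Let $c$ be any configuration. If the skeleton halts in fewer than $T(m)$ steps from $c$, then $u^{T(m)}c=0$. Otherwise, by Lemma 3.3, there is a time $t\le T(m)$ at which some frame created during the run has $p\mid\nu$. Every coefficient of $u^tc$ is then divisible by $p$.

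In both cases $u^{T(m)}c\equiv0\pmod p$. By Lemma 2.1, $u^{T(m)}=0$ in $R\otimes\mathbf F_p$.

*Proof of (2).* Let $v$ be the configuration at line 0 in which $\mathsf X$ is $1^j\#$, and the other space, work and frame stacks are empty. Let $t\ge j$ be the time at which the outermost frame has been popped, and let $v'$ be the resulting configuration.

By Lemma 3.2, we have $u^t(vc)=\mu\cdot v'c$ for every configuration $c$. Here $\mu$ is the product, over all frames created, of the number of histories ending with flag $0$. By (3.1), $\mu$ is a product of primes in $S$, and it does not depend on $c$. Lemma 2.1 gives $u^ts_v=\mu s_{v'}$. Multiplying by $s_{v'}^*$ proves (2). ∎

### 3.4. Proof of Theorem 1.4

Let $G=H^6\times\langle\theta\rangle$, where $\theta$ has infinite order. This group has a finite classifying space of dimension $25$, and it depends on neither $S$ nor $N$.

Put $Q=P^{\otimes6}$. Since $P$ is flat over $\mathbf Z$, the tensor product of six copies of the resolution in Lemma 2.2 is a finite free resolution of $Q$ over $\mathbf Z[H^6]$, of length $18$. The element $u$ of Proposition 3.1 acts on $Q$ by Corollary 2.3. Define
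$$V=\mathrm{coker}\bigl(1-\theta u:\ Q[\theta^{\pm1}]\longrightarrow Q[\theta^{\pm1}]\bigr).$$

The map $1-\theta u$ is injective, as one sees from the term of lowest degree in $\theta$. Lift it to the induced resolution of $Q[\theta^{\pm1}]$ over $\mathbf ZG$. The mapping cone of the lift is a finite free resolution of $V$ of length $19$.

As a $\mathbf Z[H^6]$-module, $V$ is the direct limit of the system
$$Q\xrightarrow{\,u\,}Q\xrightarrow{\,u\,}Q\xrightarrow{\,u\,}\cdots.$$
In particular, it is a torsion-free $\mathbf Z[1/N]$-module. For a field $k$, the module $Q\otimes k$ is finitely generated over $k[H^6]$. Hence $V\otimes k=0$ if and only if $u$ is nilpotent on $Q\otimes k$.

If the characteristic of $k$ is a prime dividing $N$, then $Q\otimes k=0$. If it lies in $S$, then $u$ is nilpotent by Proposition 3.1(1). In every other case, including characteristic zero, $Q\otimes k$ is non-zero and the integers $\mu$ of Proposition 3.1(2) are invertible in $k$. So $u$ is not nilpotent. This proves (3), and shows that $V\ne0$. ∎

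## 4. Realization by finite complexes

Not every module is the homology of an equivariant Moore space [Ca]. We avoid the obstructions by inverting a few small primes, which is the reason for allowing general $N$ in Theorem 1.4. In this section we take
$$N=2\cdot3\cdot5\cdot7\cdot11,\qquad d=22.$$

**Lemma 4.1.** *If $V$ is a torsion-free $\mathbf Z[1/N]$-module, then $H_i(K(V,d),\mathbf Z)=0$ for $d<i\le d+20$.*

*Proof.* Passing to a direct limit, we may assume that $V=\mathbf Z[1/N]^r$. For $1\le j\le20=d-2$, the group $\pi_{d+j}$ of a wedge of $r$ spheres $S^d$ is a sum of $r$ copies of the $j$-th stable stem. By Serre [S1], this stem is finite and has no $p$-torsion when $j<2p-3$. It therefore vanishes once $N$ is inverted.

So the natural map from the localized wedge of spheres to $K(V,d)$ is $(d+21)$-connected. The lemma follows. ∎

**Proposition 4.2.** *Let $\Sigma$ satisfy (1) or (2) of Theorem 1.3, and let $BG$ be a finite classifying space of dimension $25$ for $G$. There is a finite complex $Y$, obtained from $BG$ by attaching cells of dimensions between $22$ and $41$, such that for every field $k$:*

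1. *if $\operatorname{char}k\in\Sigma$, then $\overline H_*(\widetilde Y,k)=0$;*
2. *if $\operatorname{char}k\notin\Sigma$, then $H_{22}(\widetilde Y,k)\ne0$.*

*If $\Sigma$ is the set of all primes, then $\overline H_*(\widetilde Y,\mathbf Z)$ is a non-zero $\mathbf Q$-vector space concentrated in degree $22$.*

*Proof.* Wedging a complex with fundamental group $G$ with the Moore space $S^d\cup_pe^{d+1}$ adds a summand $\mathbf F_p[G]$ to the integral homology of its universal cover in degree $d$. So in case (1) of Theorem 1.3, it suffices to wedge $BG$ with one such Moore space for each prime $p\notin\Sigma$.

Suppose that we are in case (2). Apply Theorem 1.4 with $S=\Sigma$, and let
$$0\to F_{19}\to\cdots\to F_0\to F_{-1}=V\to0$$
be the resulting resolution. Let $E$ be the Borel construction for the based action of $G$ on $K(V,d)$. It contains $BG$ as a section, and $\widetilde E\simeq K(V,d)$.

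For $0\le j\le19$ we construct a finite complex $Y_j\supset BG$ and a map $Y_j\to E$ extending the section. The relative chain complex of $(\widetilde Y_j,\widetilde{BG})$ will be $F_j\to\cdots\to F_0$, with $F_0$ in degree $d$, and the map on $H_d$ will be induced by $F_0\to V$.

To form $Y_0$, wedge $BG$ with one $d$-sphere for each basis element of $F_0$. Map these spheres to $E$ using $F_0\to V=\pi_d(E)$.

Suppose that $Y_j$ has been constructed, with $j<19$. By Lemma 4.1 and the exactness of the resolution, $H_i(\widetilde E,\widetilde Y_j)=0$ for $i\le d+j$. For the same reasons, the boundary map gives an isomorphism
$$H_{d+j+1}(\widetilde E,\widetilde Y_j)\simeq\ker(F_j\to F_{j-1}).$$
By the relative Hurewicz theorem, this module is $\pi_{d+j+1}(E,Y_j)$. For each basis element of $F_{j+1}$, attach one $(d+j+1)$-cell along its image in this relative homotopy group. This defines $Y_{j+1}$, together with its map to $E$.

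The reduced homology of $\widetilde Y_{19}$ is $V$, concentrated in degree $d$. Since $V$ is torsion-free, the reduced homology with coefficients in $k$ is $V\otimes k$. This vanishes exactly when the characteristic lies in $\Sigma$ or is a prime dividing $N$.

Finally, let $Y$ be the wedge of $Y_{19}$ with the spaces $S^d\cup_pe^{d+1}$ for the primes $p\mid N$ which are not in $\Sigma$. If $\Sigma$ is the set of all primes, there are no such $p$, and $V$ is a $\mathbf Q$-vector space. ∎

## 5. Proofs of Theorems 1.1, 1.2 and 1.3

### 5.1. Necessity

**Lemma 5.1.** *If $\Gamma$ is of type $F$, then $\Sigma(\Gamma)$ satisfies (1) or (2) of Theorem 1.3.*

*Proof.* Let $C_*$ be a finite free resolution of $\mathbf Z$ over $\mathbf Z\Gamma$. Given an integer $n$ and a character $\chi:\Gamma\to k^\times$, consider the complex
$$\mathrm{Hom}_{\mathbf Z\Gamma}(C_{n-*},k\Gamma),$$
made into a complex of left modules by $g\cdot\phi=\chi(g)\,\phi\,g^{-1}$. It is a bounded complex of finitely generated free modules. Hence $\Gamma$ is a Poincaré duality group over $k$ if and only if, for some $n$ and $\chi$, this complex is chain homotopy equivalent to $C_*\otimes k$.

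Such an equivalence is specified by a finite amount of data: the integer $n$, the values of $\chi$ on generators, and finitely many matrices over $k\Gamma$. These must satisfy finitely many identities.

If such data exist over $\mathbf Q$, they are defined over $\mathbf Z[1/m]$ for some $m$. They can then be reduced modulo every prime not dividing $m$. This gives (1) when $0\in\Sigma(\Gamma)$.

Since $\Gamma$ is finitely presented, the valid identities in $\mathbf F_p\Gamma$ can be recursively enumerated, uniformly in $p$. Searching through all primes and all possible data enumerates the primes in $\Sigma(\Gamma)$. This gives (2) when $0\notin\Sigma(\Gamma)$. ∎

### 5.2. The reflection group trick

Let $X$ be a connected finite complex, and let $L\subset X$ be a subcomplex triangulated as a flag complex, with vertex set $I$. For $i\in I$, let $L_i$ be the closed star of $i$ in the barycentric subdivision of $L$. Let $\epsilon_i$ be the $i$-th basis vector of $(\mathbf Z/2)^I$. Define
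$$\mathscr U(X)=\bigl((\mathbf Z/2)^I\times X\bigr)/\sim,\qquad(g,\xi)\sim(g+\epsilon_i,\xi)\ \text{ for }\xi\in L_i.$$
This is a connected finite complex. It is a union of copies of $X$, called *chambers*, and it retracts onto each of them. We use the following theorem of Davis [D1], [D3, §11.1].

**Theorem 5.2 (Davis).**

1. *If $X$ is aspherical, then so is $\mathscr U(X)$.*
2. *If $X$ is a compact orientable PL $n$-manifold and $L$ is a PL triangulation of its boundary, then $\mathscr U(X)$ is a closed orientable $n$-manifold.*

Part (1) does not require $X$ to be a manifold. Indeed, let $L'$ be the preimage of $L$ in the contractible space $\widetilde X$. Then the universal cover of $\mathscr U(X)$ is homotopy equivalent to the Davis complex of the right-angled Coxeter group with nerve $L'$, which is contractible.

### 5.3. Sufficiency

Let $\Sigma$ satisfy (1) or (2) of Theorem 1.3, let $Y$ be as in Proposition 4.2, and let $n\ge83$. A simplicial complex of dimension at most $41$ which is homotopy equivalent to $Y$ embeds in $\mathbf R^n$. Let $W$ be a regular neighbourhood of it, and let $L$ be a flag PL triangulation of $\partial W$. Let $X\supset W$ be the mapping cylinder of a cellular classifying map $W\to BG$. Put
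$$M=\mathscr U(W)\ \subset\ M'=\mathscr U(X).$$
By Theorem 5.2, $M$ is a closed orientable $n$-manifold, and $M'$ is a finite aspherical complex.

The complex $M'$ is obtained from $M$ by gluing a copy of $X$ to each chamber $W$. Since $\pi_1(W)\to\pi_1(X)$ is an isomorphism, so is $\pi_1(M)\to\pi_1(M')$. Call this group $\Gamma$. It is of type $F$. The retractions show that the fundamental group $G$ of each chamber injects into $\Gamma$.

By excision, the relative chain complex $C_*(M',M;\mathbf Z\Gamma)$ is the direct sum, over the chambers, of the complexes induced from $C_*(X,W;\mathbf ZG)$. Since $BG\subset Y$ is a section of the classifying map, $C_*(X,W;\mathbf ZG)$ is homotopy equivalent to $C_*(Y,BG;\mathbf ZG)$ shifted up by one degree. We draw two conclusions.

First, since $\widetilde{M'}$ is contractible, we have for every commutative ring $\Lambda$
$$\overline H_j(\widetilde M,\Lambda)\simeq\bigoplus\overline H_j(\widetilde Y,\Lambda),\tag{5.1}$$
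where the sum runs over a non-empty index set.

Second, $C_*(M',M;\mathbf Z\Gamma)$ is homotopy equivalent to a free complex in degrees at most $42$. Together with Poincaré duality for the manifold $M$, this gives
$$H^i(\Gamma,k\Gamma)\simeq H^i(M,k\Gamma)\simeq H_{n-i}(\widetilde M,k)\qquad\text{for }i\ge43.\tag{5.2}$$

Suppose that $\operatorname{char}k\in\Sigma$. Then $C_*(M',M;k\Gamma)$ is a bounded acyclic complex of free modules, so it is contractible. Hence (5.2) holds for all $i$. By (5.1), $\widetilde M$ is $k$-acyclic. So $H^i(\Gamma,k\Gamma)$ is $k$ for $i=n$ and vanishes otherwise. That is, $\Gamma$ is a Poincaré duality group of dimension $n$ over $k$.

Suppose that $\operatorname{char}k\notin\Sigma$. Since $n-22\ge43$, equations (5.1) and (5.2) show that $H^n(\Gamma,k\Gamma)$ and $H^{n-22}(\Gamma,k\Gamma)$ are both non-zero. So $\Gamma$ is not a Poincaré duality group of any dimension over $k$.

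Thus $\Sigma(\Gamma)=\Sigma$. With Lemma 5.1, this proves Theorem 1.3.

Now take $\Sigma$ to be the set of all primes. This gives Theorem 1.1. In this case, by (5.1) and the last assertion of Proposition 4.2, the reduced integral homology of $\widetilde M$ is a non-zero $\mathbf Q$-vector space concentrated in degree $22$. The simply connected space $\widetilde M$ is therefore a rational space which is not contractible. Its homotopy groups are $\mathbf Q$-vector spaces, and $\pi_{22}(M)\ne0$. This proves Theorem 1.2. ∎

**Remark 5.3.** When $\Sigma$ is the set of prime factors of an integer $m$, no machine is needed. One may replace $G$ by $\mathbf Z=\langle\theta\rangle$, and $V$ by $\mathbf Z[\theta^{\pm1}]/(1-m\theta)\simeq\mathbf Z[1/m]$. The operator $u$ plays the role of a non-zero integer $m$ with infinitely many prime factors. We have made no attempt to minimize the bound $83$.
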